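# Fault-Tolerant Random-Access Computation from Local Testing

Claude

*Autonomous unpublished manuscript*

**Abstract**

We show that every deterministic word-RAM program can be run on a memory that is being corrupted by an adaptive, computationally unbounded adversary, at a cost that is additive in the number of faults. A program with time $T$ and space $S$ is simulated, despite $\delta$ faults, in time $(T+S+\delta)\cdot\mathrm{polylog}$ and space $(1+o(1))S+\delta\cdot\mathrm{polylog}$. The simulator is randomized and has polylogarithmically many safe, private bits. To our knowledge, all earlier general simulations multiply the running time by $\delta$, and additive bounds were known only for particular problems.

The main tool is the nesting idea of Kumar and Mon (STOC 2024): test that a block of a codeword is lightly corrupted, and only then descend into one sub-block. We design the test so that a failure also points to a cell that can probably be repaired. This gives a code that can be read in polylogarithmic amortized time while it is under attack. We then show how to write such codewords, and how to compute with them, inside the faulty memory itself.

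## 1 Introduction

The faulty-memory RAM of Finocchi and Italiano [FI04] is a random-access machine in which an adversary may overwrite up to $\delta$ memory words, at places and times of its choice. Only a small safe memory is out of its reach, and nothing marks a word as corrupted. Any algorithm can be protected by keeping $2\delta+1$ copies of each word, but this multiplies time and space by $\delta$. A long line of work replaces this multiplicative cost by an additive one for individual problems, including sorting and searching [FI04, FGI09], dictionaries [BFF+07], priority queues [JMM07], selection [KT12], and dynamic programming [CFFS17]. It leaves open the general question of whether *every* algorithm can be protected at additive cost.

Error-correcting codes are the natural tool, but random access is an obstacle. A block that survives $\delta$ faults has more than $\delta$ words, and we cannot afford to decode one at every access. Locally decodable codes avoid this, but at constant rate no polylogarithmic-query construction is known for word-sized symbols. Kumar and Mon [KM24] achieve polylogarithmic query complexity for *relaxed* local correction, where the corrector may give up when it sees corruption. We use their idea to answer the general question, up to polylogarithmic factors.

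**Theorem** (informal, see Theorem 4.1). *Every deterministic program with time $T$ and space $S$ can be simulated on a memory subject to $\delta$ adversarial faults in time $(T+S+\delta)\cdot\mathrm{polylog}$ and space $(1+o(1))S+\delta\cdot\mathrm{polylog}$. The simulation uses $\mathrm{polylog}$ safe bits and succeeds with high probability. Here $\mathrm{polylog}$ is in $T+S+\delta$.*

The bound $\delta$ only has to hold in each window of $(S+\delta)\cdot\mathrm{polylog}$ steps. So with $(1+o(1))S$ memory, the machine withstands an inverse-polylogarithmic *rate* of faults throughout its run, in bursts as large as $S/\mathrm{polylog}$. We also show that every data structure can be made lossless, with amortized time $(t+\delta)\cdot\mathrm{polylog}$ for an operation that originally took time $t$ (Corollary 4.2).

Our assumptions are as follows. The input is supplied in encoded form or on a reliable read-only device, since otherwise one fault can destroy it. The adversary sees the whole faulty memory, but not the safe memory, the coins, or the addresses being read. The safe memory is polylogarithmic, whereas most of the problem-specific results use $O(1)$ safe words. We use no cryptographic assumption, and we have not optimized the exponents.

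### 1.1 Techniques

A machine that has just computed a value cannot make it durable without writing $\delta$ words, so recent work is always exposed. We therefore protect work in proportion to its size. The last $2^j$ steps are recorded in a form that takes about $2^j$ faults to destroy, and they are redone if the record is lost. Lost work is then paid for by the faults that caused the loss.

#### 1.1.1 Prior Constructions

Caminiti, Finocchi, Fusco, and Silvestri [CFFS17] use this principle for dynamic programming. They detect corruption with secret fingerprints and recompute the affected subproblem. A fingerprint certifies a block only after the entire block has been read, which suits the regular access pattern of a dynamic program. It does not suit a program that follows pointers through a large array. Indeed, without a bound on the faults, small private memory cannot certify individual reads with few queries against an unbounded adversary [NR09].

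Christiano, Demaine, and Kishore [CDK11] store data in coded blocks of about $\delta$ words and decode them in a safe memory of $\Theta(\delta)$ words. For a general program this costs about $\delta$ per access.

#### 1.1.2 Our Construction

Kumar and Mon impose checks on a codeword at a sequence of nested scales. Suppose a block is known to be lightly corrupted. Then each half of it is moderately corrupted at worst, and a local test on that half either finds corruption or shows that it too is lightly corrupted. Repeating this down to one symbol costs the *sum* of the costs of the tests. Cohen and Yankovitz [CY24] observed that the tests only need to work near the code. Three further difficulties arise in a running machine.

First, we cannot give up when a test fails, because a single fault would then stall the computation. Our test predicts a random symbol from its neighbors and compares the prediction with memory. At the first scale where a mismatch appears, the prediction is much more likely to be right than wrong, so we write it back. The number of failed reads is then proportional to the number of faults.

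Second, the memory changes during a read. The adversary could plant a false block while we fetch a symbol and remove it before we run the tests. We make all the accesses of one read at secret random times within a common window, so that the tests and the fetch see the same time-averaged word.

Third, codewords must be computed in the faulty memory. Following Spielman [Spi96a], our code consists of the message followed by an encoding of a much shorter string of parities. We compute these parities from protected copies of the two halves of the message. A secret fingerprint checks the result as it is written, and we start over if the check fails. The same scheme combines the records of two consecutive runs of the program into one. In both recursions, each level adds a polylogarithmic amount to the cost of a fault.

### 1.2 Related Work

**Resilient algorithms.** Table 1 compares the approaches. The problem-specific results lose no polylogarithmic factor, and many are deterministic and accept unencoded inputs, in exchange for guarantees that concern only the uncorrupted items. Our theorem does not subsume them. Christiano, Demaine, and Kishore remark that their $\Theta(\delta)$ safe words may be unnecessary. Corollary 4.2 confirms this for randomized, amortized bounds, up to polylogarithmic factors.

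| Technique | Applies to | Time | Safe words | Due to |
|---|---|---|---|---|
| replication | all programs | $O(\delta T)$ | $O(1)$ | folklore |
| resilient merging | sorting | $O(n\log n+\delta^2)$ | $O(1)$ | [FGI09] |
| coded blocks | arrays, lists, trees | $+\tilde O(\delta)$ per operation | $\Theta(\delta)$ | [CDK11] |
| fingerprints | dynamic programming | additive $\mathrm{poly}(\delta)$ | $O(\log n)$ | [CFFS17] |
| nested testing | all programs | $\tilde O(T+S+\delta)$ | $\mathrm{polylog}$ | this work |

Table 1: Computing in the presence of $\delta$ memory faults.

**Other fault models.** Fault-tolerant circuits have been studied under random faults [vN56, Spi96b] and adversarial faults [GS95, ABG+26]. Those results do not preserve the cost of a random access. Protection at many scales goes back to Gács [Gác86], and charging rewinds to errors is standard in interactive coding [Sch96, EHK+23].

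**Local and space-efficient codes.** Error-correcting data structures [CGW13], amortized relaxed decoders [BZ26], and small-space decoders [CM25, FRW26] deal with a corrupted word that stays fixed while it is read. Locally updatable codes [CKO14] use a hierarchy of encoded logs similar to ours. They restrict the corruption of recent writes, and their information-theoretic construction has polynomial read locality. Our method of checking a run by sorting its accesses and comparing fingerprints comes from [GS89, Lip90, BEG+94].

## 2 Preliminaries

### 2.1 General Notation

The word size $w$ is assumed to be sufficiently large. We identify words with the field $\mathbb F$ of size $2^w$, and we let $\mathbb K$ be its extension of degree $2w$. Both can be constructed in time $\mathrm{poly}(w)$ [Sho90]. Let $L$ be the least power of two that is at least $w^2$, and put

$$D=L^{12},\qquad g=L^{10}/8,\qquad Q=12w^2LD,\qquad \xi=2^{-w^2}.$$

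Thus $L,D,g,Q$ are $\mathrm{poly}(w)$. The length of every string that we encode is a power of two, and is at most $2^{2w}$. A *dyadic interval* is a subinterval of $[0,1)$ of the form $[a2^{-j},(a+1)2^{-j})$ with $a,j$ nonnegative integers.

### 2.2 Error-Correcting Codes

We use a systematic Reed–Solomon code over $\mathbb F$. It appends $2g$ *parity symbols* to $D$ symbols and corrects any $g$ errors among all $D+2g$. Its generator matrix can be computed, and it can be decoded, in time $\mathrm{poly}(w)$.

We apply this code to three partitions, any two of which form an expander. Pairwise expanding partitions are used similarly by Golowich [Gol24].

**Lemma 2.1** (see Appendix A). *For every power of two $N$ with $D\le N\le 2^{2w}$, there are three partitions of an $N$-element set into groups of size $D$ with the following properties.*

1. *The groups containing a given element, and the members of a given group, can be listed in time $\mathrm{poly}(w)$.*
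2. *If at most a $\beta$ fraction of the groups of each partition are marked, then at most a $3\beta(\beta+4/L^3)$ fraction of the elements lie in two or more marked groups.*

### 2.3 Programs and Faulty Machines

**Definition 2.2** (program). A *program* with space $S$ has a memory of $S$ words and a state $z$ of $O(1)$ words. In one step it reads the word $u$ at address $\mathrm{addr}(z)$, computes $(z',u')=\phi(z,u)$, writes $u'$ to that address, and moves to state $z'$. The functions $\mathrm{addr}$ and $\phi$ are computable in time $\mathrm{poly}(w)$. A halted program changes neither its state nor its memory. Its input and output are its initial and final memory contents.

**Definition 2.3** (faulty machine). A *faulty machine* has a safe memory of $\mathrm{poly}(w)$ bits, a source of uniformly random integers, and a faulty memory whose *cells* hold one word each. A *step* is a $\mathrm{poly}(w)$-time computation in safe memory, followed by at most one read, write, or output of a word.

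Before each step, an adversary may overwrite cells. Each overwrite is a *fault*. The adversary is computationally unbounded and knows the program, the input, the step count, and all previous writes and outputs. It observes nothing else.

We may assume that the adversary is deterministic.

*Remark 2.4.* Consider a fixed number of consecutive steps in which only the last can be a write or an output. All faults made just before these steps are determined by the history preceding them. In particular, they do not depend on coins drawn during these steps.

### 2.4 Fingerprints

A *fingerprint test* draws a secret uniform $r\in\mathbb K$, evaluates at $r$ a polynomial of degree at most $2^{2w}$ that is defined by a stream of words, and accepts if the value is zero. Each of our tests uses a fresh $r$, which affects nothing except accumulators in safe memory until the stream ends. The stream is therefore independent of $r$. So the probability that the test accepts a nonzero polynomial is at most $2^{2w}/|\mathbb K|\le\xi$.

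## 3 Construction

### 3.1 A Nested Code

We lay out a string of length $n$ along $[0,1)$, so that its $i$th symbol occupies $[i/n,(i+1)/n)$ for $0\le i<n$.

**Definition 3.1.** Let $y\in\mathbb F^n$ with $n\ge D$. For every dyadic interval $I$ containing $N\ge D$ symbols of $y$, partition those symbols in the three ways of Lemma 2.1, and compute the parity symbols of every group.

Collect these in a string $\Sigma(y)$ of length $n/L$, as follows. Cut $\Sigma(y)$ into $n/D$ blocks of $D/L$ symbols. The interval $I$ contains $N/D$ blocks, and the $i$th of them receives the parity symbols of the $i$th group of each partition. Unused positions are zero.

A block lies in at most $2w+1\le L$ dyadic intervals, so it receives at most $6gL\le D/L$ symbols, and everything fits. The parities computed for $I$ are located inside $I$.

The map $\Sigma$ is linear. Each output depends on at most $D$ inputs, and each input affects at most $6gL$ outputs. Both lists, with their coefficients, are computable in time $\mathrm{poly}(w)$.

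**Definition 3.2.** For $x\in\mathbb F^n$, let

$$\mathrm{Enc}(x)=\begin{cases}x&\text{if }n<D,\\ (x,\ \mathrm{Enc}(\Sigma(x)))&\text{if }n\ge D.\end{cases}$$

Thus $\mathrm{Enc}(x)$ consists of *layers* $y^0=x,\ y^1,\dots,y^\tau$, where $y^{t+1}=\Sigma(y^t)$ and $\tau\le 2w$. Each layer is laid out along $[0,1)$. Layer $t$ is *active* in a dyadic interval $I$ if $I$ contains at least $D$ of its symbols.

An *array of length $n$ holding $x$* stores each symbol of layer $0$ in one cell, and each symbol of layer $t\ge1$ in $L^{t-1}$ cells. Arrays of length less than $D$ are kept in safe memory instead.

Every layer occupies at least $n/L$ cells, and the array occupies $n+\tau n/L\le(1+2/w)n$ cells in total. The layers active in $I$ form an initial segment, and the last layer is never active.

### 3.2 Reading and Repairing

Fix an array of length $n\ge D$. A cell is *wrong* if it does not hold the true value of its symbol. A *sample* of a symbol is the content of a uniformly random one of its cells. An *estimate* of a symbol is the most frequent value among $w^3$ samples.

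A *trial* at a dyadic interval $I$ with at least one active layer is the following test.

1. Choose a uniformly random active layer $t$, and a uniformly random symbol $v$ of that layer in $I$. Take one sample of $v$.
2. For each of the three groups of $I$ containing $v$, estimate its $D$ members and $2g$ parity symbols. Decode them to obtain a value for $v$, using $0$ if decoding fails.
3. The *prediction* is the majority of the three values, or $0$ if there is none. The trial *objects* if the sample from step 1 differs from the prediction.

A *probe* for a symbol $u$, in any layer, descends toward $u$. Let $[0,1)=I_0\supset I_1\supset\dots\supset I_h$ be the chain of dyadic intervals ending at the interval of $u$.

1. Run $8w^2LD$ trials at each $I_j$ that has an active layer, and order the trials by increasing $j$. Also estimate $u$.
2. If no trial objects, return the estimate of $u$.
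3. Otherwise, take the first objecting trial and write its prediction into the cell that it sampled in its step 1. Return no answer. We call this a *repair*.

All cells to be sampled can be chosen in advance. Let $q=\mathrm{poly}(w)$ bound the number of samples. A probe lasts exactly $q^2+1$ steps. The samples are assigned, uniformly at random, to distinct steps among the first $q^2$. The repair, if any, occupies the last step.

To analyze a probe, condition on the history before it. By Remark 2.4, the memory contents at each of its steps are now fixed. It is also fixed whether the probe is *quiet*, meaning that no fault hits the array during it.

In an *ideal* probe, the sampling times are independent and uniform among the first $q^2$ steps. The real probe is the ideal one conditioned on the times being distinct, an event of probability at least $1/2$.

Call a symbol *heavy* if an ideal sample of it is wrong with probability at least $1/3$. By Hoeffding's inequality, an ideal estimate of any other symbol is wrong with probability at most $e^{-w^3/18}\le \xi/(6D)$. Let $\rho_t(I)$ be the fraction of the length of $I$ covered by heavy symbols of layer $t$. Call $I$ *tame* if $\rho_t(I)\le1/D$ for every $t$.

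If layer $t$ is not active in $I$, then any symbol of that layer meeting $I$ covers more than a $1/D$ fraction of $I$. Hence

$$I\text{ tame and }t\text{ not active in }I\quad\Longrightarrow\quad\rho_t(I)=0.\tag{1}$$

**Lemma 3.3.** *Let $I$ be a tame interval with an active layer, and let $\bar\rho$ be the mean of $\rho_t(I)$ over its active layers. An ideal trial at $I$ objects with a correct prediction with probability at least $7\bar\rho/24-\xi$. It makes a wrong prediction with probability at most $\bar\rho/24+\xi$.*

*Proof.* Fix an active layer $t$ with $N$ symbols in $I$, and abbreviate $\rho_t=\rho_t(I)$. Mark a group if more than $g$ of its $D+2g$ symbols are heavy. Within one partition these sets of symbols are disjoint, and they lie in $I$, in layers $t$ and $t+1$. So the fraction of marked groups is at most

$$\beta_t:=\frac DN\cdot\frac{N\rho_t+(N/L)\rho_{t+1}}{g}=8L^2\left(\rho_t+\frac{\rho_{t+1}}L\right)\le\frac{16L^2}{D}\le\frac1{L^3}.$$

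By Lemma 2.1, at most a $15\beta_t/L^3$ fraction of the symbols lie in two or more marked groups. By (1), the first inactive layer has no heavy symbol in $I$, so the mean of $\beta_t$ over the active layers is at most $16L^2\bar\rho$. Thus $v$ lies in two or more marked groups with probability at most $240\bar\rho/L\le\bar\rho/24$.

The trial makes at most $6D$ estimates. Except with probability $\xi$, all its estimates of non-heavy symbols are correct, and then every unmarked group decodes correctly. This bounds the probability of a wrong prediction.

The sample in step 1 is wrong with probability at least $\bar\rho/3$. Subtracting the probability of a wrong prediction gives the other bound. $\square$

The next lemma is the Kumar–Mon descent, together with a guarantee for the case in which it stops early. Call a repair *good* if it writes the true value of the symbol, and *bad* otherwise.

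**Lemma 3.4.** *Suppose that at most $n/(3LD)$ cells of the array are wrong at some time during the sampling steps of a probe.*

1. *The probe returns a wrong value with probability at most $2\xi$.*
2. *If the probe is quiet, then $\Pr[\text{bad repair}]\le\frac17\Pr[\text{good repair}]+3q\xi$.*

*Proof.* At least a third of the cells of a heavy symbol are wrong at some time, and every layer has at least $n/L$ cells. So $I_0$ is tame. Let $j$ be the largest index such that $I_0,\dots,I_j$ are all tame.

If $j=h$, then $u$ is not heavy, so its ideal estimate is wrong with probability at most $\xi$.

If $j<h$, then some layer $t$ has $\rho_t(I_{j+1})>1/D$, and hence $\rho_t(I_j)>1/(2D)$. By (1), this layer is active in $I_j$. There are at most $L$ layers, so $\bar\rho\ge1/(2LD)$ at $I_j$. By Lemma 3.3, each ideal trial at $I_j$ objects with probability at least $1/(8LD)$. The trials are independent, so

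$$\Pr[\text{no trial at }I_j\text{ objects}]\le e^{-w^2}\le\xi.\tag{2}$$

In both cases, the ideal probe returns a wrong value with probability at most $\xi$. Conditioning on distinct times at most doubles this, which proves the first claim.

In a quiet probe the sampling times are irrelevant, so the real and ideal probes have the same distribution of outcomes. For the $i$th trial, let $a_i$ and $b_i$ be the probabilities that it objects with a wrong and with a correct prediction. Let $\pi_i$ be the probability that no earlier trial objects. By independence,

$$\Pr[\text{bad repair}]=\sum_i\pi_ia_i,\qquad\Pr[\text{good repair}]=\sum_i\pi_ib_i.$$

For trials at $I_0,\dots,I_j$, Lemma 3.3 gives $a_i\le b_i/7+2\xi$. By (2), all later trials together contribute at most $\xi$ to the first sum. There are at most $q$ trials, and the second claim follows. $\square$

We can now define the procedure **Read**. It repeats probes until one returns a value. Each array has a counter of its repairs in safe memory. Once the counter exceeds $3w^2n/Q$, the array is *retired*, and Read returns $0$ without probing.

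**Proposition 3.5.** *Let an array of length $n$ be written with a codeword. At any moment before the array is discarded, let $f$ be the number of faults in its cells since the writing began. Except with probability $2^{3w}\xi$, the following hold throughout the first $2^{2w}$ steps of the machine.*

1. *Every Read that finishes while $f\le n/Q$ returns the correct symbol.*
2. *The array has undergone at most $4w^2f$ repairs.*

*Proof.* Put $\sigma=n/Q$. Call a probe *eligible* if $f\le\sigma$ at its end. By Remark 2.4, eligibility is determined before the probe starts. No probe is run on a retired array, and only faults and repairs can make a cell wrong. So during an eligible probe, at most $\sigma+3w^2\sigma\le n/(3LD)$ cells are ever wrong, and Lemma 3.4 applies. By a union bound, no eligible probe returns a wrong value, except with probability $2^{2w+1}\xi$.

Let $G$ and $B$ count the good and bad repairs made so far by quiet eligible probes. Conditioned on the past, each such probe multiplies $4^B2^{-G}$ by a factor whose expectation is

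$$1+3\Pr[\text{bad}]-\tfrac12\Pr[\text{good}]\le1+9q\xi.$$

After dividing by $1+9q\xi$ for each such probe, we get a nonnegative supermartingale. Since $(1+9q\xi)^{2^{2w}}\le2$, the maximal inequality shows that $2B-G\le w^2$ at all times, except with probability $\xi$.

Assume that neither exception occurs, and that $f\le\sigma$. At most $f$ probes are not quiet. A good repair in a quiet probe turns a wrong cell into a correct one. A cell can become wrong only through a fault, a repair in a non-quiet probe, or a bad repair in a quiet probe. Therefore $G\le2f+B$. Together with $2B-G\le w^2$, this gives $B\le2f+w^2$ and $G\le4f+w^2$. So there have been at most $7f+2w^2$ repairs.

If $f=0$, no trial ever objects. Hence, while $f\le\sigma$, there are at most $3w^2f$ repairs. In particular the array is not retired, and the first claim follows. Once $f>\sigma$, retirement limits the number of repairs to $3w^2\sigma+1\le4w^2f$. $\square$

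### 3.3 Writing an Array

The procedure **Commit** receives a purported codeword as a stream, one layer after another. It writes each symbol to all of that symbol's cells, and it checks that the stream is a codeword.

For the check, list the fewer than $n$ linear forms $y^{t+1}_i-\Sigma(y^t)_i$ as $\ell_0,\ell_1,\dots$, and apply a fingerprint test to $\sum_k\ell_kX^k$. The value of this polynomial at $r$ is a linear combination of the symbols, and each coefficient is computable in time $\mathrm{poly}(w)$. So the value can be accumulated as the stream passes. The test concerns the values that the machine writes, and later faults have no effect on it.

We only ever read arrays that Commit has accepted, or that were present initially. Call an execution *sound* if, during its first $2^{2w}$ steps,

- no fingerprint test accepts a nonzero polynomial, and
- the conclusion of Proposition 3.5 holds for every such array.

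There will be at most $w$ initial arrays. By a union bound, the execution is sound except with probability $2^{6w}\xi\le2^{-w}$. *From now on we consider the first $2^{2w}$ steps of a sound execution*, and all arguments are deterministic.

An *operation* is one call to Read, or one write by Commit. We count these even for arrays in safe memory. Repairs will be counted separately in Section 4. A procedure call has *cost $(b,c)$* if, at every moment, it has performed at most $b+cf$ operations, where $f$ is the number of faults since the call began. The operations of its subcalls are included.

**Lemma 3.6** (restarting). *Let $b\ge1$ and $\sigma>0$. Suppose that, as long as an attempt at some task has seen $f\le\sigma$ faults, it has performed at most $b+cf$ operations and has not rejected. Run attempts until one succeeds, abandoning an attempt and all its subcalls when it rejects or exceeds $b+c\sigma$ operations. The resulting procedure has cost $(b,\ c+2b/\sigma)$.*

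*Proof.* An attempt that has seen $f>\sigma$ faults has performed at most $b+c\sigma+1\le(c+2b/\sigma)f$ operations. Every abandoned attempt is of this kind. The current attempt is either of this kind or has performed at most $b+cf$ operations. Sum over the attempts. $\square$

A *source* is a routine that returns a requested symbol of a string using at most $D$ Reads. The procedure **Seal** turns a source for a string of length $n$ into an array. If $n<D$, it copies the string into safe memory. Otherwise, it runs the following attempt under Lemma 3.6, with the parameters given in the proof below.

1. Seal the two halves of the string, obtaining arrays $A_0$ and $A_1$.
2. Seal the image under $\Sigma$ of their concatenation, obtaining an array $Y$ of length $n/L$. The source for this call reads $A_0$ and $A_1$.
3. Commit a new array, taking layer $0$ from the original source and the remaining layers from $Y$. If Commit accepts, return this array and discard the others.

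The purpose of step 1 is that the source in step 2 reads stored arrays and never calls another source. This keeps the costs of the sources from multiplying.

**Proposition 3.7.** *Let $P=48Dw^2LQ$. Consider any initial part of a call to Seal during which all answers of its source agree with a string $x\in\mathbb F^n$. During this part the call has cost $(Pn,P)$, and any array that it returns holds $x$.*

*Proof.* A stream accepted by Commit is a codeword whose layer $0$ came from the source. So a returned array holds $x$.

For $n=2^k$, we prove by induction that the cost is $(b_k,kc)$, where

$$b_k=4D(k+1)2^k,\qquad c=24DwLQ.$$

This suffices because $k\le2w$. The case $n<D$ is immediate.

Let $n\ge D$ and $\sigma=n/(LQ)$, and consider an attempt that has seen $f\le\sigma$ faults. By induction, $A_0$ and $A_1$ hold the halves of $x$. They were written during the attempt, so Proposition 3.5 shows that they are read correctly. Hence the source in step 2 is correct, and $Y$ holds $\Sigma(x)$. Since $\sigma=(n/L)/Q$, the array $Y$ is also read correctly. So the stream in step 3 is $\mathrm{Enc}(x)$, and Commit does not reject.

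Step 3 makes $n$ calls to the source, at most $n$ further Reads, and at most $2n$ writes. This is at most $2Dn$ operations. The three subcalls see disjoint sets of faults, so the attempt has performed at most

$$2b_{k-1}+b_{k-\log_2L}+2Dn+(k-1)cf\ \le\ 4Dkn+2Dn+2Dn+(k-1)cf\ =\ b_k+(k-1)cf$$

operations. We apply Lemma 3.6 with these parameters. Since $2b_k/\sigma=8D(k+1)LQ\le c$, the call has cost $(b_k,kc)$. $\square$

### 3.4 Boosting the Length of a Computation

The *entry* of a program step consists of the step number, the state before the step, and the word read. It determines the address accessed, the word written, and the next state. We pad each entry to $e$ words, where $e$ is a constant power of two.

**Definition 3.8.** The *record* of $2^j$ consecutive steps lists their entries twice: first in order of time, and then in lexicographic order of (address, time). Its length is $n_j=2^{j+1}e$. A *view* for time $a$ is a source for the program's memory just before step $a$.

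We use two routines on records.

- *Merging.* Arrays holding the records of two consecutive runs of equal length give a source for the combined record. The first list is a concatenation. An entry of the second list is found by binary search in the two sorted lists.
- *Extending a view.* A view for the start of a run, together with the run's record, gives a view for its end. Search the sorted list for the last access to the requested address, and use the old view if there is none.

Our views will involve $O(w)$ records, so both routines use $O(w^2)\le D$ Reads. We give every binary search a fixed number of iterations, so this bound holds even when Reads return wrong values.

Given a time $a$, a state $z$, and a view $V$, the *record test* makes one pass over a purported record. It checks three conditions.

1. The first list has step numbers $a,a+1,\dots$. Its first state is $z$, and each later state follows from the preceding entry.
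2. The second list is strictly increasing in (address, time). If an entry has the same address as its predecessor, then the word it reads is the word written by the predecessor. Otherwise, the word it reads is the value that $V$ gives for that address.
3. The two lists are equal as multisets. Regard entries as elements of $\mathbb K$, and apply a fingerprint test to the difference between the products $\prod(X-\text{entry})$ over the two lists.

**Lemma 3.9.** *If $z$ is the true state before step $a$ and $V$ answers correctly, then the record test accepts the true record and no other string.*

*Proof.* The true record passes. Conversely, suppose that a string passes. The execution is sound, so its two lists contain the same entries. We show by induction on time that each entry is true.

By condition 1, the entry has the true state, and hence the true address. By condition 2, the word that it reads is the one written by the latest earlier entry with that address. If there is no such entry, it is the word given by $V$. In both cases it is the true word. So the first list is true, and the second is its sorted copy. $\square$

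The procedure **Run**$(j,a,z,V)$ produces the record of the $2^j$ steps that start at time $a$. For $j=0$, it calls $V$ once and builds the record in safe memory. For $j\ge1$, it runs the following attempt under Lemma 3.6.

1. Let $A_1=\mathrm{Run}(j-1,a,z,V)$. Compute the next state $z'$ from the last entry of its first list.
2. Let $A_2=\mathrm{Run}(j-1,a+2^{j-1},z',V')$, where $V'$ is $V$ extended by $A_1$.
3. Seal the merge of $A_1$ and $A_2$, obtaining an array $A_3$.
4. Read the codeword in $A_3$ and Commit it to a new array, feeding layer $0$ to the record test for $(a,z,V)$. If both accept, return the new array and discard the others.

**Proposition 3.10.** *There is $P'=\mathrm{poly}(w)$ with the following property. Suppose that $z$ is the true state before step $a$, and consider any initial part of a call $\mathrm{Run}(j,a,z,V)$ during which $V$ answers correctly. During this part the call has cost $(P'2^j,P')$, and any array that it returns holds the true record.*

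*Proof.* Correctness follows from Lemma 3.9. It holds however badly $A_1,A_2,A_3$ have been corrupted, because step 4 tests the stream that is actually written.

We prove by induction that the cost is $(b'_j,\ P+jc')$, where

$$b'_j=2P(j+1)n_j,\qquad c'=24wPQ.$$

The case $j=0$ is immediate. For $j\ge1$, let $\sigma=n_{j-1}/Q$, and consider an attempt that has seen $f\le\sigma$ faults. By Proposition 3.5, each of $A_1,A_2,A_3$ is read correctly once it has been built. So, in turn, $A_1$ holds the true record, $z'$ and $V'$ are correct, $A_2$ holds the true record, and $A_3$ holds the combined record. Step 4 therefore does not reject.

Computing $z'$ and performing step 4 take at most $(D+5)n_j\le Pn_j$ operations. By induction and Proposition 3.7, the attempt has performed at most

$$2b'_{j-1}+2Pn_j+(P+(j-1)c')f=b'_j+(P+(j-1)c')f$$

operations. We apply Lemma 3.6 with these parameters. Since $2b'_j/\sigma=8P(j+1)Q\le c'$, the induction is complete. Finally $j\le2w$, so a suitable $P'$ exists. $\square$

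*Remark 3.11.* A subcall whose source or view has been corrupted may return a false array, or it may restart again and again. No guarantee is needed in that case. The attempt that owns the corrupted array checks its own result and enforces its own limit on operations.

*Remark 3.12.* Each call receives an output area from its caller and allocates its temporary arrays on a stack. Their lengths decrease geometrically down the recursion, so Seal uses $O(n)$ cells and Run uses $O(2^j)$ cells. The recursion has depth $O(w)$. Each level keeps its counters, accumulators, and short arrays in $\mathrm{poly}(w)$ safe bits.

## 4 Final Construction

Given $S$ and $\delta$, let $n_*$ be the least power of two that is at least $\max(S/w,\ Q\delta,\ D)$. The *checkpoint* of a memory image $x\in\mathbb F^S$ is obtained by padding $x$ with zeros, cutting it into $\lceil S/n_*\rceil\le w$ segments of length $n_*$, and storing each segment as an array. This encoding does not depend on the program.

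**Theorem 4.1** (Fault-tolerant simulation). *For every program there is a polynomial $p$ such that the following holds for all sufficiently large $w$ and all $1\le T,S,\delta\le2^w$. There is an explicit faulty machine with $p(w)$ safe bits and*

$$S+O(S/w)+\delta\, p(w)$$

*cells that has the following guarantee. Suppose that the program uses space $S$ and halts within $T$ steps on input $x$, and that the machine starts with the checkpoint of $x$ in its faulty memory. Suppose that the adversary causes at most $\delta$ faults in any $(S+\delta)p(w)$ consecutive steps. Then, with probability at least $1-2^{-w}$, the machine halts within $(T+S+\delta)p(w)$ steps and outputs the output of the program.*

*Proof.* The machine keeps the program's state in safe memory and works in $\lceil T/n_*\rceil$ *epochs*. Each epoch simulates $n_*$ program steps, numbered from the start of the epoch, as follows.

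1. Call Run with the checkpoint as the view, obtaining a record $A$. Update the state from $A$.
2. For each segment in turn, Seal its new contents into a spare area, using the old segment extended by $A$ as the source. The area of the old segment then becomes the spare.

One last epoch reads the checkpoint and outputs it.

All lengths are at most $2en_*\le2^{2w}$. The checkpoint and the spare area occupy at most $(1+2/w)(S+2n_*)$ cells. By Remark 3.12, everything else occupies $O(n_*)$ cells. This gives the space bounds.

Assume that the execution is sound. We show by induction that each epoch is correct and lasts at most $\Lambda=n_*\cdot\mathrm{poly}(w)$ steps, for a polynomial fixed below. We take $p$ large enough that any $2\Lambda$ consecutive steps contain at most $\delta$ faults.

Consider the first $\Lambda$ steps of an epoch. Every array in use was written in this epoch or the previous one, or is an initial array and this is the first epoch. Arrays that coexist occupy disjoint cells. So the fault counts $f$ of Proposition 3.5, summed over all these arrays, total at most $\delta$. This has two consequences.

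- There are at most $4w^2\delta$ repairs.
- Since $\delta\le n_*/Q$, the segments and the record $A$ are read correctly.

By Propositions 3.7 and 3.10, the calls made by the epoch therefore return correct arrays. Since $\delta\le n_*$, the epoch performs at most $n_*\cdot\mathrm{poly}(w)$ operations. The same bound holds for the output epoch.

Every probe either completes a Read or makes a repair, and it takes $q^2+1$ steps. So the epoch takes at most $n_*\cdot\mathrm{poly}(w)$ steps, for a polynomial that does not depend on $\Lambda$. Choosing $\Lambda$ larger than this bound completes the induction.

The whole run takes at most $(T/n_*+2)\Lambda\le(T+S+\delta)p(w)$ steps. This is less than $2^{2w}$, so the run lies within the range covered by soundness. The execution is sound with probability at least $1-2^{-w}$. $\square$

If the input is instead on a reliable read-only device, an initial epoch builds the checkpoint with Seal, and the same bounds hold.

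The simulation also applies online. By a *data structure* we mean a program that serves requests. Each request places $O(1)$ words in the state. The program then runs until it halts with the answer in its state, and that answer must be delivered before the next request arrives.

**Corollary 4.2** (Lossless data structures). *Let a data structure use space $S$ and serve its $i$th request in $t_i$ steps, where $S\le 2^w$ and $\sum_i(t_i+\delta)\le2^w$. For a suitable polynomial $p$, it can be simulated with the space bounds and against the adversaries of Theorem 4.1. With probability at least $1-2^{-w}$, all answers are correct and, for every $k$, the first $k$ requests take at most $p(w)\sum_{i\le k}(t_i+\delta)$ steps.*

*Proof.* Let $m\le n_*$ be the least power of two that is at least $\max(Q\delta,D)$. Pad each request with idle program steps to a positive multiple of $m$ steps. Simulate each batch of $m$ steps with Run, using the checkpoint extended by the current records as the view. After the last batch of a request, obtain the answer from its record.

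Maintain the records as a binary counter [BS80]: whenever the two newest have equal length, replace them by a sealed merge. Merging and extending do not require the state to carry over unchanged between batches. Once a record covers $n_*$ steps, update the checkpoint as in Theorem 4.1 and start a new epoch. There are $O(w)$ records at any time, and they fit in $O(n_*)$ cells.

Every record in the counter has length at least $Q\delta$ and is used within a single epoch. So the induction in Theorem 4.1 again shows that these records and the checkpoint are read correctly.

The first $u\ge1$ batches of an epoch make $u$ calls to Run and seal merges of total length $O(umw)$. They update the checkpoint only if $um=n_*$. The faults and repairs contribute $\delta\cdot\mathrm{poly}(w)$ steps, and $\delta\le m$. Hence these batches take $um\cdot\mathrm{poly}(w)$ steps. This bounds the length of an epoch, as the induction requires, and summing over epochs gives the stated time. $\square$

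*Remark 4.3.* The secrecy of read addresses is used only within a single probe. Both results therefore remain true if the adversary learns every read address after a delay of $q^2+1$ steps. We do not know whether they can be made deterministic, or whether $O(1)$ safe words suffice.

## A Three Expanding Partitions

We use the small-bias set of Alon, Goldreich, Håstad, and Peralta [AGHP92].

*Proof of Lemma 2.1.* Write $N=2^kD$, so that $k\le2w$. Let $E$ be the field with $L^2$ elements, and fix a basis of $E$ over $\mathbb F_2$, with its coordinate inner product. Put $Z=E^2$, and define

$$s:Z\to\mathbb F_2^k,\qquad s(x,y)=\big(\langle x^i,y\rangle\big)_{0\le i<k}.$$

For nonzero $\chi\in\mathbb F_2^k$, we have $\langle\chi,s(x,y)\rangle=\langle\sum_i\chi_ix^i,\ y\rangle$. Averaging over $y$ first gives

$$\mu(\chi):=\mathbb E_{z\in Z}(-1)^{\langle\chi,s(z)\rangle}=\Pr_x\Big[\sum_i\chi_ix^i=0\Big]\le\frac{2w}{L^2}.$$

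In particular, $\mu(\chi)^2\le4/L^3$.

Since $|Z|^3=D$, we may identify the ground set with $\mathbb F_2^k\times Z^3$. For $c\in\{1,2,3\}$, the groups of the $c$th partition are the fibers of

$$h_c(v,z_1,z_2,z_3)=v+s(z_c).$$

A fiber contains exactly one element for each triple $(z_1,z_2,z_3)$. So it has size $D$ and can be listed in time $\mathrm{poly}(w)$.

Let $M_c\subseteq\mathbb F_2^k$ be the set of marked groups of partition $c$, and put $\mu(0)=1$. For $c\ne c'$ and a uniformly random element, Fourier expansion gives

$$\Pr[h_c\in M_c\text{ and }h_{c'}\in M_{c'}]=\sum_\chi\widehat{1_{M_c}}(\chi)\,\widehat{1_{M_{c'}}}(\chi)\,\mu(\chi)^2\le\beta^2+\frac{4\beta}{L^3}.$$

The term $\chi=0$ contributes at most $\beta^2$, and the other terms are bounded by Cauchy–Schwarz and Parseval. Summing over the three pairs $\{c,c'\}$ proves the lemma. $\square$
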